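\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}

\newcommand{\half}{\tfrac{1}{2}}
\newcommand{\f}{f\times \chi}
\newcommand{\summ}{\mathop{{\sum}^{\star}}}
\newcommand{\chiq}{\chi \bmod q}
\newcommand{\sym}{\mathrm{sym}^2 f}
\newcommand{\ma}{\mathbf{a}}
\newcommand{\mn}{\mathbf{n}}
\newcommand{\mw}{\mathbf{w}}
\newcommand{\mb}{\mathbf{b}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\LE}{\mathsf{E}}
\newcommand{\LF}{\mathsf{F}}
\newcommand{\LH}{\mathsf{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\baselineskip=17pt

\title[Twists of Hecke $L$-functions of large weight]{The second moment of Dirichlet twists of Hecke $L$-functions of large weight}
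\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Take a cuspidal Hecke eigenform
\begin{align*}
f(z)=\sum_{n\ge 1} a_f(n)n^{\frac{k-1}{2}}e(nz),\qquad a_f(1)=1,
\end{align*}
of weight $k$ for the full modular group. By Deligne's theorem $|a_f(n)|\le d(n)$. For each primitive character $\chi$ modulo $q$, the series $\sum a_f(n)\chi(n)n^{-s}$ defines an entire function $L(\f,s)$, and
\begin{align}\label{fe}
L(\f,\half+s)=i^k\frac{\tau(\chi)^2}{q}\Big(\frac{q}{2\pi}\Big)^{-2s}\frac{\Gamma(\frac k2-s)}{\Gamma(\frac k2+s)}L(f\times\overline{\chi},\half-s),
\end{align}
with $\tau(\chi)$ the Gauss sum \cite[Prop. 14.20]{IK}. At $\half+it$ the analytic conductor is therefore of size $(q\kappa)^2$, where
\begin{align*}
\kappa=k+|t|.
\end{align*}

Write $\summ$ for a sum over primitive characters and $q\psi(q)$ for their number. Put $K=2L(\sym,1)/\zeta(2)$ and
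\begin{align*}
P_q(s)=\prod_{p|q}\Big(\sum_{\nu\ge0}\frac{a_f(p^\nu)^2}{p^{\nu s}}\Big)^{-1}.
\end{align*}
Extending work of Stefanicki \cite{St}, Gao, Khan and Ricotta \cite{GKR} showed that
\begin{align}\label{gkr}
\summ_{\chiq} |L(\f,\half)|^2=KP_q(1)\psi(q)q\log q\Big(1+O_f\big((\log\log q)^{-1}\big)\Big)
\end{align}
for a set of $q$ of density one. After lower order terms are included, a power of $q$ can be saved. This was done for factorable moduli by Blomer and Mili\'cevi\'c \cite{BM}, for primes in \cite{BFKMM,KMS}, and for all moduli by Mili\'cevi\'c, Qin and Wu \cite{MQW} and by Pascadi \cite{Pa}. Blomer and Pascadi \cite{BP} then obtained the error term $O_f(q^{1-1/90+\epsilon})$.

In each of these works the form is fixed. Some growth of $t$ is allowed in \cite{BFKMMS} and by Gao and Zhao \cite{GZ}. The range in \cite{GZ}, again for fixed $f$, is $|t|\le q^{1/8-\epsilon}$ for prime $q$; for suitably factorable $q$ it depends on the factorization and is at most $q^{19/40}$. We know of no asymptotic formula with an explicit range for the weight. In this paper we ask how large $k$ and $t$ may be in terms of $q$. We reach $q^{1/4}$ for every modulus and $q^{1/2}$ for almost every modulus, with a power saving in both cases.

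Define $\Delta(q)$, which depends also on $f$ and $t$, by
\begin{multline}\label{main}
\summ_{\chiq} |L(\f,\half+it)|^2\\
=KP_q(1)\psi(q)q\Big(\log\frac{q}{2\pi}+\Re\frac{\Gamma'}{\Gamma}\big(\tfrac k2+it\big)+\frac{P_q'}{P_q}(1)+c_f\Big)+\Delta(q),
\end{multline}
where $c_f=\gamma+\frac{L'}{L}(\sym,1)-2\frac{\zeta'}{\zeta}(2)$.

\begin{theorem}\label{allq}
Let $0<\eta<\frac14$. For every modulus $q$, and all $f$ and $t$ with $k+|t|\le q^{1/4-\eta}$, we have
\begin{align}
\Delta(q)\ll q^{1-\eta^2/4+\epsilon},
\end{align}
with an implied constant depending only on $\eta$ and $\epsilon$. For fixed $f$ and $t$ we have $\Delta(q)\ll q^{1-1/48+\epsilon}$.
\end{theorem}

\begin{theorem}\label{mostq}
For each $\eta>0$ there is a $\delta>0$ with the following property. For all $f$, $t$ and $Q\ge1$, the number of $q\in(Q,2Q]$ with $|\Delta(q)|>q^{1-\delta}$ is $O_\eta\big((k+|t|)^2Q^{\eta}\big)$.
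\end{theorem}

\noindent The main term of (\ref{main}) is $\gg q^{1-\epsilon}$ for large $q\not\equiv2\bmod 4$ and $\kappa\le q$. Indeed $K\gg k^{-\epsilon}$ by \cite{HL}, the Hadamard product gives $c_f\ge-\log k-O(1)$, and $P_q'(1)/P_q(1)\ll\log\log q$. So Theorem \ref{mostq} gives an asymptotic formula for almost all moduli when $\kappa\le q^{1/2-\eta}$. At the end of this range the conductor is nearly the cube of the size of the family, where in (\ref{gkr}) it is the square.

As in \cite{BM,BFKMM}, we treat some ranges of the off-diagonal terms as shifted convolution sums and others as bilinear forms with Kloosterman sums. Three things change when the weight is large.

First, the shifted convolution sums must be bounded with good dependence on $\kappa$. We use the Kirillov model, following Blomer and Harcos \cite{BH1,BH2}, together with a Sobolev argument of Bernstein and Reznikov \cite{BR}. The use of H\"older's inequality to avoid the Ramanujan conjecture is taken from \cite{BM}.

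Second, the bilinear forms become almost as long as the modulus. We study them through the action of $SL_2(\Z)$ on the projective line, as did Shkredov \cite{Sh}, Pascadi \cite{Pa}, and Blomer and Pascadi \cite{BP}. Our estimate is elementary and relies on the boundedness of the coefficients.

Third, there is a new range which neither method covers. There we apply van der Corput differencing along a horocycle, in the spirit of Venkatesh \cite{Ve}, and then change cusps.

At $\kappa=q^{1/4}$ the bilinear forms have length $q$, and we have not been able to pass this point for every modulus. Our error terms also remain far from the $O(q^{1/2+\epsilon})$ that the conjectures of \cite{CFKRS} suggest for fixed $f$.

From now on no implied constant depends on $f$ or $t$. We assume $\kappa\le q$, and write $A\lesssim B$ when $A\ll_\epsilon q^\epsilon B$ for all $\epsilon>0$.

\section{Proof of Theorem \ref{allq}}

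We start from two familiar formulas; see \cite[(3.8) and Theorem 5.3]{IK}.

\begin{lemma}[\bf Orthogonality]\label{ortho}
If $m$ and $n$ are prime to $q$, then
\begin{align}
\summ_{\chiq}\chi(m)\overline{\chi}(n)=\sum_{\substack{dr=q\\ m\equiv n\bmod d}}\mu(r)\phi(d).
\end{align}
\end{lemma}

\begin{lemma}[\bf Approximate functional equation]\label{afe}
For primitive $\chi$,
\begin{align}
|L(\f,\half+it)|^2=\sum_{m,n}\frac{a_f(m)a_f(n)\chi(m)\overline{\chi}(n)}{m^{1/2+it}n^{1/2-it}}V\Big(\frac{mn}{q^2}\Big),
\end{align}
where $V(x)=\frac{1}{\pi i}\int_{(1)}\mathcal G(s)x^{-s}\frac{ds}{s}$ and, for $-1\le\Re s\le A$,
\begin{align*}
\mathcal G(s)=e^{s^2}\,\frac{\Gamma(\frac k2+it+s)\Gamma(\frac k2-it+s)}{(2\pi)^{2s}|\Gamma(\frac k2+it)|^2}\ll_A\kappa^{2\Re s}e^{-|s|}.
\end{align*}
\end{lemma}

\noindent The terms $m=n$ contribute
\begin{align*}
\frac{q\psi(q)}{\pi i}\int_{(1)}P_q(1+2s)\frac{\zeta(1+2s)L(\sym,1+2s)}{\zeta(2+4s)}\mathcal G(s)q^{2s}\frac{ds}{s}
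\end{align*}
to the second moment. Move the contour to $\Re s=-\frac14+\epsilon$. The pole at $s=0$ gives the main term of (\ref{main}). The remaining integral contributes $\lesssim q^{1/2}$ by the convexity bound, as $\sym$ has conductor $\asymp k^2$.

Call $W$ \emph{admissible} if $W(y)=y^{-it}\omega(y)$, where $\omega$ is supported in a fixed compact subset of $(0,\infty)$ and $\omega^{(\nu)}\ll_\nu1$. In the terms $m\ne n$ we make a smooth dyadic partition, and separate the variables by taking the integral for $V$ on $\Re s=\epsilon$. Our estimates will involve only finitely many derivatives of $\omega$, so the decay of $\mathcal G$ absorbs their dependence on $s$. To bound $\Delta(q)/q$ it thus suffices to bound
\begin{align}\label{E}
\E=\sum_{dr=q}\frac{\mu(r)\phi(d)}{q}\sum_{\substack{m\equiv n\bmod d\\ m\ne n,\ (mn,q)=1}}\frac{a_f(m)a_f(n)}{\sqrt{mn}}W_1\Big(\frac mM\Big)\overline{W_2\Big(\frac nN\Big)}
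\end{align}
for admissible $W_1,W_2$ supported in $[\half,2]$ and $MN\lesssim(q\kappa)^2$. By symmetry we take $M\ge N\ge\half$. With
\begin{align}\label{T}
T=\kappa\sqrt{M/N},\qquad\text{we have}\qquad M\lesssim qT,\quad N\lesssim q\kappa^2/T.
\end{align}
The inner sum in (\ref{E}) has $O(MN/d)$ terms, whence
\begin{align}\label{trivial}
\E\lesssim\frac{\sqrt{MN}}{q}=\frac{\kappa M}{qT}.
\end{align}

\subsection{Shifted convolution sums}
Let $G=PGL_2^+(\R)$ and
\begin{align*}
\mn(x)=\mat1x01,\quad \ma(y)=\mat y001,\quad \mw=\mat0{-1}10,\quad \mb=\mat1{-1}10.
\end{align*}
By the theory of the Kirillov model (see \cite{BH1}), for admissible $W$ and $x>0$ the representation generated by $f$ contains a smooth function $\varphi_{W,x}$ on $SL_2(\Z)\backslash G$ with
\begin{align*}
\varphi_{W,x}(\mn(u)\ma(y))=\sum_{n\ge1}\frac{a_f(n)}{\sqrt n}W\Big(\frac{ny}{x}\Big)e(nu).
\end{align*}
It satisfies $\varphi_{W,x}(g\ma(y))=\varphi_{W,x/y}(g)$. For $\Phi$ on $\Gamma_0(\ell)\backslash G$ put
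\begin{align*}
\widehat\Phi(h;y)=\int_0^1\Phi(\mn(u)\ma(y))e(-hu)\,du,\qquad
\Sigma_\Phi(d,y_0)=\sum_{\substack{h\ne0\\ d|h}}\sup_{y\ge y_0}|\widehat\Phi(h;y)|.
\end{align*}
The next lemma is proved in Section \ref{secshift}. In it $T$ is a free parameter, and $T$, $\ell$, $d$ and $1/y_0$ are at most a fixed power of $q$.

\begin{lemma}\label{shift}
Let $W_1,W_2$ be admissible and $T\ge\kappa$. Let $\Phi$ be either the function
\begin{align}\label{first}
\Phi(g)=\varphi_{W_1,T}(\ma(\ell_1)g)\overline{\varphi_{W_2,\kappa^2/T}(\ma(\ell_2)g)},\qquad \ell=\ell_1\ell_2,
\end{align}
or its right translate by $\mw$, or the function
\begin{align}\label{second}
\Phi(g)=\varphi_{W_1,T}(g\mb\mn(1))\overline{\varphi_{W_2,T}(g\mb)},\qquad\ell=1.
\end{align}
Then
\begin{align}\label{single}
\Sigma_\Phi(d,y_0)^2\lesssim\ell\,(T+\kappa^2)\,\frac{T+\sqrt d}{d}\Big(1+\frac{1}{dy_0}\Big),
\end{align}
and for any weights $\nu(d)\ge0$,
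\begin{align}\label{many}
\Big(\sum_d\nu(d)\Sigma_\Phi(d,y_0)\Big)^2\lesssim\ell\,(T+\kappa^2)\Big(T+\frac1{y_0}\Big)\sum_d\frac{\nu(d)^2}{d}.
\end{align}
In the case (\ref{second}) we have $\widehat\Phi(0;y)\lesssim T^{-2}+((T+\kappa^2)y)^{1/2}$. If $\Phi$ is $|\varphi_{W_1,\kappa}|^2$ or its right translate by $\mw$, then $\widehat\Phi(0;y)\lesssim1$ for $y\ge1/q$.
\end{lemma}

For $\Phi$ of level one let $\cT_d\Phi(g)=\frac1d\sum_\sigma\Phi(\sigma g)$, where $\sigma$ runs over the matrices $\mat bu0c$ with $bc=d$ and $0\le u<c$. This is a Hecke operator, so $\cT_d\Phi$ is again left invariant under $SL_2(\Z)$. Summing over $u$ gives
\begin{align}\label{hecke}
|\cT_d\Phi(\mn(x)\ma(y))|\le\sum_{bc=d}\frac1b\Big(|\widehat\Phi(0;by/c)|+\Sigma_\Phi(c,y/c)\Big).
\end{align}
We apply this first to
\begin{align*}
\cN(d)=\max_{W\in\{W_1,W_2\}}\ \sup_{x>0}\ \cT_d\big(|\varphi_{W,x}|^2\big)(1).
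\end{align*}
The quantity under the supremum is $\cT_d(|\varphi_{W,\kappa}|^2)(\ma(\kappa/x))$. When $x>\kappa$ we replace $\ma(\kappa/x)$ by $\mw\ma(\kappa/x)=\ma(x/\kappa)\mw$. In either case (\ref{hecke}) applies with $y\ge1$, and
\begin{align}\label{norm}
\cN(d)\lesssim1+\sum_\Phi\sum_{bc=d}\frac1b\,\Sigma_\Phi(c,1/c),
\end{align}
where $\Phi$ runs over $|\varphi_{W_1,\kappa}|^2$, $|\varphi_{W_2,\kappa}|^2$ and their translates by $\mw$.

\subsection{Balanced ranges}
Define $\varpi(\ell)$ by
\begin{align*}
\sum_\ell\varpi(\ell)\ell^{-s}=\prod_{p|q}\big(1-a_f(p)p^{-s}+p^{-2s}\big).
\end{align*}
Then $\varpi(\ell)\lesssim1$, and $\varpi*a_f$ is the restriction of $a_f$ to the integers prime to $q$. Taking $\Phi$ as in (\ref{first}) and $T$ as in (\ref{T}), we get
\begin{align}\label{balanced}
\E=\sum_{dr=q}\frac{\mu(r)\phi(d)}{q}\sum_{\ell_1,\ell_2|q^2}\frac{\varpi(\ell_1)\varpi(\ell_2)}{\sqrt{\ell_1\ell_2}}\sum_{\substack{h\ne0\\ d|h}}\widehat\Phi(h;T/M).
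\end{align}
Since $M/T\lesssim q$, it follows from (\ref{single}) that
\begin{align}\label{A}
|\E|^2\lesssim\frac{(T+\kappa^2)(T+\sqrt q)}{q}.
\end{align}

\subsection{Intermediate ranges}
Suppose that $M\ge\kappa q$, and let $1\le X\le q/(8N)$. The condition $m\ne n$ in (\ref{E}) now holds automatically, and $(m,d)=1$ follows from $(n,q)=1$. Removing the coprimality of $m$ with the other primes of $q$ introduces a variable $\ell|r^2$ prime to $d$. By Cauchy's inequality in $n$,
\begin{align*}
|\E|^2\lesssim\sum_{dr=q}\sum_{\substack{\ell|r^2\\(\ell,d)=1}}\frac1{r^2}\sum_{n\le2N}|C(n)|^2,\quad
C(n)=\sum_{\ell m\equiv n\bmod d}\frac{a_f(m)}{\sqrt m}W_1\Big(\frac{\ell m}{M}\Big).
\end{align*}
Let $\varphi=\varphi_{W_1,M/(\ell d)}$ and $Y=\lceil X/r\rceil$. For $\sigma=\mat1u0d$ we have
\begin{align*}
\frac1Y\sum_{z=1}^{Y}\varphi(\sigma\mn(\ell z))=\sum_{n\bmod d}C(n)e\Big(\frac{n\overline\ell u}{d}\Big)\cdot\frac1Y\sum_{z=1}^Ye\Big(\frac{nz}{d}\Big).
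\end{align*}
If $r\le X$ then $2NY\le d/2$, so the last factor has modulus at least $2/\pi$ for $n\le2N$. If $r>X$ then it has modulus $1$, and the integers $n\le2N$ meet each residue class $O(r/X)$ times. Apply Parseval's identity in $u$, extend the sum by positivity to all the matrices $\sigma$ in $\cT_d$, and open the square. This gives
\begin{align}\label{vdc}
|\E|^2\lesssim\sum_{dr=q}\sum_{\ell|r^2}\frac{1}{rX}\sum_{0\le z<X/r}|I(z)|,\qquad I(z)=\frac1d\sum_\sigma\varphi(\sigma\mn(\ell z))\overline{\varphi(\sigma)}.
\end{align}

Clearly $I(0)\le\cN(d)$. For $z\ge1$ let $\Phi$ be the function (\ref{second}) with both weights equal to $W_1$, and with $T_z=Mz/d\ge\kappa z$ in place of $T$. Then $I(z)=\cT_d\Phi(\ma(\ell z)\mb^{-1})$. In $G$ we have
\begin{align*}
\ma(\ell z)\mb^{-1}=\mw\,\mn\big(-\tfrac1{\ell z}\big)\ma\big(\tfrac1{\ell z}\big),
\end{align*}
and the factor $\mw$ may be dropped. Hence by (\ref{hecke}) and Lemma \ref{shift},
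\begin{align}\label{Iz}
I(z)\lesssim\frac1{z^2}+\Big(\frac{T_z+\kappa^2}{d}\Big)^{1/2}+\sum_{bc=d}\frac1b\,\Sigma_\Phi\Big(c,\frac{1}{c\ell z}\Big).
\end{align}

Assume in addition that $\kappa^2\ll\sqrt q$ and $MX\le q^{3/2}$. Then (\ref{norm}) and (\ref{single}) give $\cN(d)\lesssim\sqrt r$. For $1\le z<X/r$ we have $T_z\le MX/q\le\sqrt q$ and $\ell z/d\le r^2X/q$. So by (\ref{single}) the last two terms of (\ref{Iz}) are $\lesssim r(X(T_z+\kappa^2)/\sqrt q)^{1/2}$. We conclude that
\begin{align}\label{B}
|\E|^2\lesssim\frac1X+\Big(\frac{X(MX/q+\kappa^2)}{\sqrt q}\Big)^{1/2}.
\end{align}

\subsection{Unbalanced ranges}
Here we need the following estimate, which is proved in Section \ref{secbil}. Put $\delta_j=\frac{1}{4j(j+1)}$.

\begin{lemma}\label{bilinear}
Let $j\ge2$ and $c\ge1$ be integers, and let $c^{1/(2j)}\le L\le c^{1-1/j}$. If $\alpha$ and $\beta$ are each supported on an interval of length at most $L$, then
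\begin{align}
\sum_{m,n}\alpha_m\beta_nS(m,n;c)\ll_{j,\epsilon}c^{1-\delta_j+\epsilon}\,\|\alpha\|_2\,L^{1/2}\|\beta\|_\infty.
\end{align}
\end{lemma}

\noindent We deduce that for fixed $j\ge3$,
\begin{align}\label{C}
\E\lesssim q^{-\delta_j}\qquad\text{if}\quad M>4N\quad\text{and}\quad(q\kappa)^2/M\ll q^{1-1/j}.
\end{align}
As there are no terms $m=n$, we can restore the sum over $\chi$ in (\ref{E}). Mellin inversion and (\ref{fe}) give
\begin{align*}
\sum_m\frac{a_f(m)\chi(m)}{\sqrt m}W_1\Big(\frac mM\Big)=\frac{\tau(\chi)^2}{q}\sum_m\frac{a_f(m)\overline\chi(m)}{\sqrt m}W^*(m),
\end{align*}
where $W^*(m)\ll_A(1+mM/(q\kappa)^2)^{-A}$ does not depend on $\chi$. For $(mn,q)=1$, opening the Gauss sums and using Lemma \ref{ortho} yields
\begin{align*}
\summ_{\chiq}\tau(\chi)^2\overline\chi(mn)=\sum_{\substack{dr=q\\(d,r)=1}}\mu(r)\phi(d)S(m\overline r,n\overline r;d).
\end{align*}
(If a prime $p$ divides $(d,r)$, then shifting the variable of one Gauss sum by $q/p$ shows that the term vanishes.) So we need only bound
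\begin{align}\label{dual}
\frac{1}{r^2d}\Big|\sum_{m\asymp M'}\sum_{n\asymp N}\alpha_m\beta_nS(m\overline r,n\overline r;d)\Big|,
\end{align}
where $\alpha_m\lesssim m^{-1/2}$ and $\beta_n\lesssim n^{-1/2}$ are supported on integers prime to $q$, and $Z=\max(M',N)\lesssim q^{1-1/j}$.

The matrix $(S(m,n;d))_{m,n\bmod d}$ has norm at most $d$, so (\ref{dual}) is $\lesssim1/r$. By Weil's bound it is also $\lesssim Z/\sqrt q$. We may therefore suppose that $r\le q^{\delta_j}$ and $Z\ge q^{1/4}$.

Fix the classes of $m$ and $n$ modulo $r$. Then $m\overline r$ and $n\overline r$ run, modulo $d$, over intervals of length $O(Z/r)$, and $d^{1/(2j)}\le Z/r\lesssim d^{1-1/j}$. Split these into $\lesssim1$ pieces if necessary, and apply Lemma \ref{bilinear} with the sup norm on the longer variable. Each of the $r^2$ pairs of classes contributes $\lesssim r^{-1/2}d^{1-\delta_j}$ to the double sum. This proves (\ref{C}).

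\subsection{Choice of parameters}
Suppose that $j\ge3$ and $\delta$ satisfy
\begin{align}\label{choice}
0<\delta\le\delta_j,\qquad\kappa^2\ll q^{\frac12-\frac1j-8\delta}.
\end{align}
We claim that $\E\lesssim q^{-\delta}$. If $T\le q^{1/2-2\delta}$ this follows from (\ref{A}). Otherwise $\kappa^2/T\ll q^{-6\delta}$, so by (\ref{T}) we have $M>4N$ and $8N\le q^{1-2\delta}$ for large $q$. We then use (\ref{trivial}) if $M<\kappa q$, use (\ref{B}) with $X=q^{2\delta}$ if $\kappa q\le M\le q^{3/2-8\delta}$, and use (\ref{C}) if $M>q^{3/2-8\delta}$. The claim follows.

For bounded $\kappa$ we can take $j=3$ and $\delta=1/48$ in (\ref{choice}). For $\kappa\le q^{1/4-\eta}$ we take $j=\lfloor1/\eta-\half\rfloor\ge3$ and $\delta=\eta^2/4$. Then $j(j+1)<\eta^{-2}$, so $\delta\le\delta_j$. Also $1/\eta<j+\frac32\le\frac32j$, so $1/j+8\delta\le\frac32\eta+2\eta^2\le2\eta$. Thus (\ref{choice}) holds, and Theorem \ref{allq} is proved.

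\section{Proof of Theorem \ref{mostq}}

Let $Q$ be large, and let $\mathbb E$ denote the average over any set of $R\ge\kappa^2Q^{2\eta}$ moduli $q\in(Q,2Q]$. The parameters $M,N$ and the weights in (\ref{E}) can be taken independent of $q$. We show that $\mathbb E|\E|\ll Q^{-3\delta}$ for some $\delta=\delta(\eta)\in(0,\frac16)$. Then $\mathbb E|\Delta(q)|\ll Q^{1-2\delta}$, so the exceptional moduli number fewer than $\kappa^2Q^{2\eta}$. The theorem follows on halving $\eta$.

In (\ref{many}) let $\nu(d)$ count the $r\in[B,2B)$ for which $dr$ lies in our set. Then $\nu(d)\ll B$, $\sum\nu(d)\lesssim R$ and $d\asymp Q/B$. So for $\Phi$ independent of $q$,
\begin{align}\label{avg}
\mathbb E\sum_{\substack{r|q\\B\le r<2B}}\Sigma_\Phi(q/r,y_0)\lesssim B\Big(\frac{\ell(T+\kappa^2)(T+1/y_0)}{QR}\Big)^{1/2}.
\end{align}
Put $\cN^*(q)=1+\sum_{r|q}r^{-3/4}\cN(q/r)$. As $\kappa^2\le R\ll Q$, we get from (\ref{norm}) and (\ref{avg}) that
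\begin{align}\label{normavg}
\mathbb E\,\cN^*(q)\lesssim1+\max_{1\le B\le2Q}B^{1/4}\kappa\Big(\frac{\kappa+Q/B}{QR}\Big)^{1/2}\ll1.
\end{align}
Let $P=Q^{c_0\eta}$, where $c_0>0$ is a sufficiently small absolute constant.

Suppose first that $T\le RQ^{-\eta}$. By (\ref{avg}), the terms of (\ref{balanced}) with $r,\ell_1,\ell_2\le P$ contribute $\lesssim P^2Q^{-\eta/2}$ on average. In the other terms we use Cauchy's inequality:
\begin{align*}
\sum_{\substack{h\ne0\\d|h}}\widehat\Phi(h;y)=\frac1d\sum_{u\bmod d}\Phi\big(\mn(\tfrac ud)\ma(y)\big)-\widehat\Phi(0;y)\lesssim\cN(d_1)^{\frac12}\cN(d_2)^{\frac12}+1,
\end{align*}
where $d_i=d/(d,\ell_i)\ge q/(r\ell_i)$. Such a term has weight
\begin{align*}
\lesssim(r^2\ell_1\ell_2)^{-1/2}\le P^{-1/8}(q/d_1)^{-3/8}(q/d_2)^{-3/8}.
\end{align*}
These terms therefore contribute $\lesssim P^{-1/8}\cN^*(q)$, which is acceptable by (\ref{normavg}).

Now suppose that $T>RQ^{-\eta}$. Then $\kappa^2/T\le Q^{-\eta}$, $N\lesssim Q^{1-\eta}$ and $M>4N$. If $M\le2\kappa Q$ we use (\ref{trivial}). If $M>RQ^{1-\eta}$ we use (\ref{C}) with $j\ge\max(3,1/\eta)$.

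In the remaining case we use (\ref{vdc}) with $X=P$. The terms $z=0$, and the first term of (\ref{Iz}), contribute $\lesssim\cN^*(q)/P$ to $|\E|^2$. Fix one of the $P^{O(1)}$ triples $(r,\ell,z)$ with $z\ge1$, and put $T'=Mrz/Q\le PRQ^{-\eta}$. The function $\Phi$ in (\ref{Iz}) depends on $q$ only through $T_z\in[T'/2,T']$. Choose a fixed test function $\omega_0$ equal to $1$ on $[\frac14,2]$. By Mellin inversion,
\begin{align*}
\varphi_{W_1,T_z}=\int_\R\rho_q(v)\,\varphi_{W^{v},T'}\,dv,\qquad W^{v}(y)=y^{-it+iv}\omega_0(y),
\end{align*}
with $\rho_q(v)\ll_A(1+|v|)^{-A}$. Inserting this in both factors reduces us to functions (\ref{second}) that do not depend on $q$. By (\ref{avg}) with $y_0=1/(2Q\ell z)$, the third term of (\ref{Iz}) is $\lesssim P^{O(1)}Q^{-\eta/2}$ on average, and the second term obeys this bound for each $q$. Hence
\begin{align*}
\mathbb E|\E|^2\lesssim P^{-1}+P^{O(1)}Q^{-\eta/2},
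\end{align*}
which saves a power of $Q$. Theorem \ref{mostq} is proved.

\section{An upper bound for shifted convolution sums}\label{secshift}

We now prove Lemma \ref{shift}. Quotients of $G$ carry their invariant probability measures. The elements
\begin{align*}
\LE=\mat0100,\qquad\LF=\mat0010,\qquad\LH=\half\mat100{-1}
\end{align*}
act by right differentiation, and $\Omega=\LH^2-\LH+\LE\LF$ is the Casimir operator.

A smooth vector $\varphi$ in the representation generated by $f$ is determined by its Kirillov function $F$ on $(0,\infty)$, through
\begin{align*}
\varphi(\mn(u)\ma(y))=\sum_{n\ge1}a_f(n)n^{-1/2}F(ny)e(nu).
\end{align*}
The norm $\|\varphi\|_0^2=\int|F(y)|^2dy/y$ is $G$-invariant, and $\|\varphi\|^2=\frac K2\|\varphi\|_0^2$ with $K\ll k^\epsilon$. As $\Omega$ acts by $\frac k2(\frac k2-1)$, the action on $F$ is
\begin{align}\label{action}
\LE=2\pi iy,\qquad\LH=y\partial_y,\qquad\LF=\frac{1}{2\pi iy}\Big(\tfrac k2\big(\tfrac k2-1\big)-y^2\partial_y^2\Big).
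\end{align}
In particular, if $W$ is admissible then each of
\begin{align}\label{closed}
x^{-1}\LE\varphi_{W,x},\qquad x\kappa^{-2}\LF\varphi_{W,x},\qquad(\LH+it)\varphi_{W,x}
\end{align}
equals $\varphi_{\widetilde W,x}$ for some admissible $\widetilde W$.

\begin{lemma}\label{local}
For admissible $W$ and all $g\in G$ and $x,Y>0$,
\begin{align}
\frac1Y\int_0^Y|\varphi_{W,x}(g\mn(u))|^2du\lesssim1+\frac{\kappa}{xY}.
\end{align}
\end{lemma}

\proof
Fix a compact neighbourhood $\mathcal B$ of the identity. We first show that for every smooth vector $\varphi$,
\begin{align}\label{ball}
\int_{\mathcal B}|\varphi(gh)|^2dh\lesssim\|\varphi\|_0^2.
\end{align}
We may suppose that $gi$ lies in the standard fundamental domain, at height $y_1$ say. Then $g\mathcal B$ consists of points $\mn(u)\ma(y)\theta$ with $u\ll y_1$, $y\ge c_1y_1$ and $\theta\in SO(2)$, for an absolute $c_1>0$. Let $F_\theta$ be the Kirillov function of the translate of $\varphi$ by $\theta$. By Parseval's identity in $u$, the left side of (\ref{ball}) is
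\begin{align*}
\ll y_1\int_{SO(2)}\int_0^\infty|F_\theta(y)|^2\sum_{n\le y/(c_1y_1)}a_f(n)^2\,\frac{dy}{y^2}\,d\theta.
\end{align*}
Now $\sum_{n\le Z}a_f(n)^2\ll k^\epsilon Z$, by Deligne's bound for $Z\le k^{10}$ and by the Rankin--Selberg method for larger $Z$. This gives (\ref{ball}).

Next we argue as in \cite{BR}. Put
\begin{align*}
\mathcal S(\varphi)=\|\varphi\|_0+\kappa^{-1}\big(\|\LE\varphi\|_0+\|\LF\varphi\|_0+\|\LH\varphi\|_0\big).
\end{align*}
Translation by $h^{-1}$, for $h\in\mathcal B$, changes this by a bounded factor. Expand that translate in the $\|\cdot\|_0$-orthonormal basis $\varphi_m$, $m=k,k+2,\dots$, on which $\LE-\LF$ acts by $im$. Evaluating at $gh$ and applying Cauchy's inequality, we find
\begin{align*}
|\varphi(g)|^2\ll\mathcal S(\varphi)^2\sum_m\frac{|\varphi_m(gh)|^2}{1+m^2/\kappa^2}.
\end{align*}
Integrating over $h\in\mathcal B$ and using (\ref{ball}) gives $|\varphi(g)|^2\lesssim\kappa\,\mathcal S(\varphi)^2$.

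Take $\xi\in L^2[0,1]$ of norm one, and let $\varphi(g)=\int_0^1\xi(u)\varphi_{W,\kappa}(g\mn(u))\,du$. Its Kirillov function $W(y/\kappa)\int_0^1\xi(u)e(uy)\,du$ is supported on $y\asymp\kappa$. By Plancherel's theorem, this function and its first two derivatives are bounded in $L^2(dy)$. So $\mathcal S(\varphi)^2\ll1/\kappa$ by (\ref{action}), and $\varphi(g)\lesssim1$. By duality the lemma holds for $x=\kappa$ and $Y=1$. In general $\varphi_{W,x}(g\mn(u))=\varphi_{W,\kappa}(g\ma(\kappa/x)\mn(ux/\kappa))$, and we cover $[0,xY/\kappa]$ by unit intervals.
\endproof

\begin{lemma}\label{sobolev}
For the function (\ref{first}) and its translate by $\mw$, put
\begin{align*}
\Lambda^2=1+\kappa^3/T^2,\qquad U=1,\qquad v_0=0.
\end{align*}
For the function (\ref{second}), put
\begin{align*}
\Lambda=1,\qquad U=1+\kappa^2/T,\qquad v_0=-2t.
\end{align*}
Then $\|D\Phi\|\lesssim\Lambda$ for each fixed word $D$ in $\LE/T$, $\LF/T$ and $(\LH-iv_0)/U$.
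\end{lemma}

\proof
Translation by $\mw$ exchanges $\LE$ with $-\LF$ and changes the sign of $\LH$, so the translate needs no separate treatment. For (\ref{first}), the product rule and (\ref{closed}) show that $D\Phi$ is a bounded combination of functions of the same shape. The same is true of (\ref{second}). There $\LE$ and $\LF$ act on each factor through bounded combinations of $\LE,\LF,\LH$, while
\begin{align*}
(\mb\mn(1))^{-1}\LH\,\mb\mn(1)=\LH-\LF,\qquad\mb^{-1}\LH\,\mb=-\LH-\LF.
\end{align*}
Thus $\LH+2it$ acts as $\LH+it-\LF$ on $\varphi_{W_1,T}$ and as $-(\LH+it+\LF)$ on $\varphi_{W_2,T}$. Both have size $U$, because $\LE$ does not appear. It remains to bound $\|\Phi\|$.

Write (\ref{first}) as $\varphi_1\overline{\varphi_2}$, and let $Y=T/\kappa^2$. The measure is right invariant, so
\begin{align*}
\|\Phi\|^2\le\Big(\sup_g\frac1Y\int_0^Y|\varphi_1(g\mn(u))|^2du\Big)\int\sup_{0\le u\le Y}|\varphi_2(g\mn(u))|^2dg.
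\end{align*}
The first factor is $\lesssim\Lambda^2$ by Lemma \ref{local}. By Sobolev's inequality in $u$, the second is $\ll\|\varphi_2\|^2+Y^2\|\LE\varphi_2\|^2\lesssim1$.

For (\ref{second}) let $\varphi_i^\sharp(g)=\sup_{1\le y\le2}|\varphi_{W_i,T}(g\ma(y))|$. Apply Sobolev's inequality to $y^{it}\varphi_{W_i,T}(g\ma(y))$. It bounds $\varphi_i^\sharp(g)^2$ by two integrals of the form $\int_1^2|\varphi_{W,T/y}(g)|^2dy$ with $W$ admissible. In the integral for $\|\Phi\|^2$, replace $g\mb$ by $g\ma(y)$ and average over $1\le y\le2$. As $\ma(y)\mn(1)=\mn(y)\ma(y)$, Lemma \ref{local} gives
\begin{align*}
\|\Phi\|^2\le\Big(\sup_g\int_1^2\varphi_1^\sharp(g\mn(y))^2dy\Big)\|\varphi_2^\sharp\|^2\lesssim1+\frac\kappa T\ll1.
\end{align*}
\endproof

\noindent In both cases $U+|v_0|\ll T$, so the word $D$ may also contain $\Omega/T^2$. Moreover
\begin{align}\label{volume}
\Lambda^2TU\le T+\kappa^2.
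\end{align}

\subsection{The spectral expansion}
Let $\mathcal A(\ell_0)$ be the set of cuspidal and unitary Eisenstein representations of $PGL_2$ of conductor $\ell_0$. A member $\pi$ has Hecke eigenvalues $\lambda_\pi(n)$ and Casimir eigenvalue $-\frac14-t_\pi^2$. Let $d\pi$ be counting measure on the cuspidal part, and Lebesgue measure in $t_\pi$ on each Eisenstein family.

Let $\Phi$ be smooth on $\Gamma_0(\ell)\backslash G$, with all derivatives of rapid decay. The spectral theorem gives functions $W_{\pi,b}$ on $\R^\times$ such that, for $h\ne0$,
\begin{align}\label{expansion}
\widehat\Phi(h;y)=\sum_{\substack{\ell_0b|\ell\\ b|h}}\int_{\mathcal A(\ell_0)}\frac{\lambda_\pi(|h|/b)}{\sqrt{|h|/b}}W_{\pi,b}(hy)\,d\pi,
\end{align}
and
\begin{align}\label{plancherel}
\sum_{\ell_0b|\ell}\int_{\mathcal A(\ell_0)}(1+|t_\pi|)^{-\epsilon}\int_{\R^\times}|W_{\pi,b}(y)|^2\frac{dy}{|y|}\,d\pi\ll\ell^\epsilon\|\Phi\|^2.
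\end{align}
The maps $\Phi\mapsto W_{\pi,b}$ carry $\LE$, $\LH$ and $\Omega$ to $2\pi iy$, $y\partial_y$ and $-\frac14-t_\pi^2$. See \cite[Section 2]{BH2}.

Inequality (\ref{plancherel}) is Plancherel's formula combined with two facts. One is the lower bound for $L$-functions on the $1$-line, due to Hoffstein and Lockhart \cite{HL} in the cuspidal case. The other is that the Gram matrix of the oldforms $g\mapsto\varphi(\ma(b)g)$, for a new vector $\varphi$ of norm one, has eigenvalues $\gg\ell^{-\epsilon}$. Indeed it is a tensor product, over $p|\ell$, of Toeplitz matrices with symbols $\asymp|L_p(\pi,\half+iv)|^2\asymp1$. Explicit orthogonalizations are given in \cite{BM} and, for Eisenstein series, in \cite{Yo}.

We also use, for $T,Z\ge1$, the estimates
\begin{align}
\label{sieve}\int_{|t_\pi|\le T}\Big|\sum_{n\le Z}\theta_n\lambda_\pi(n)\Big|^2d\pi&\ll(\ell_0TZ)^\epsilon\ell_0(T^2+Z)\sum_n|\theta_n|^2,\\
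\label{weil}\int_{|t_\pi|\le T}|\lambda_\pi(n)|^2d\pi&\ll(\ell_0Tn)^\epsilon\ell_0(T^2+\sqrt n),
\end{align}
with $\pi\in\mathcal A(\ell_0)$. The first is the large sieve of Deshouillers and Iwaniec \cite[Theorem 2]{DI}, the Eisenstein series with $|t_\pi|\le1$ being estimated trivially. For Maass forms the second follows from the Kuznetsov formula and Weil's bound \cite[Chapter 16]{IK}. For the other $\pi$ it follows from $|\lambda_\pi(n)|\le d(n)$.

\subsection{The nonzero coefficients}
We prove (\ref{single}) and (\ref{many}) together, taking $\nu$ in the first case to be the indicator of $\{d\}$. Let $Z=T/y_0$. The function $(1-\LE^2/T^2)\Phi$ also satisfies the bounds of Lemma \ref{sobolev}, and its coefficients are $(1+(2\pi hy/T)^2)\widehat\Phi(h;y)$. So the terms with $|h|\asymp AZ$, $A\ge1$, gain a factor $A^{-2}$, whereas the bounds below grow only by $A^{1/2+\epsilon}$. It is therefore enough to estimate
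\begin{align*}
J=\sum_{0<h\le Z}\theta_h\widehat\Phi(\pm h;y_h),\qquad|\theta_h|\le\sum_{d|h}\nu(d),
\end{align*}
for arbitrary $y_h>0$.

Insert (\ref{expansion}) and write $W_{\pi,b}(\pm y)=\int\widetilde W_{\pi,b}(v)y^{iv}dv$. By (\ref{plancherel}) and Lemma \ref{sobolev},
\begin{align*}
\int\Big(1+\frac{|t_\pi|}{T}\Big)^3\int_\R\Big(1+\frac{(v-v_0)^2}{U^2}\Big)|\widetilde W_{\pi,b}(v)|^2dv\,d\pi\lesssim\Lambda^2.
\end{align*}
The factor $(hy_h)^{iv}$ can be absorbed in $\theta_h$. Cauchy's inequality then gives
\begin{align}\label{cauchy}
|J|^2\lesssim\Lambda^2U\max_{\ell_0b|\ell}\ \sup_\theta\int_{\mathcal A(\ell_0)}\Big(1+\frac{|t_\pi|}{T}\Big)^{-3}\Big|\sum_{n\le Z/b}\frac{\theta_{bn}\lambda_\pi(n)}{\sqrt n}\Big|^2d\pi.
\end{align}
By (\ref{sieve}) the integral is $\lesssim\ell_0b(T^2+Z)\sum_d\nu(d)^2/d$. With (\ref{volume}) this proves (\ref{many}).

For a single $d$, only $n=sm$ occurs, where $s=d/(b,d)$ and $m\le Z/d$. The Hecke relations express the sum over $n$ as $s^{-1/2}$ times a sum, over $s'|s$, of products
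\begin{align*}
\lambda_\pi(s')A_\pi,\qquad A_\pi=\sum_{m\le Z/d}\frac{\theta'_m\lambda_\pi(m)}{\sqrt m},\qquad|\theta'_m|\le1.
\end{align*}
They also show that $\lambda_\pi(s')^2$ is a sum of terms $\lambda_\pi(n^2)$ with $n|s'$, and that $A_\pi^2$ is a sum of the same shape as $A_\pi$, with length $(Z/d)^2$ and coefficients $\lesssim1$. By Cauchy's inequality, (\ref{weil}) and (\ref{sieve}), the integral in (\ref{cauchy}) is
\begin{align*}
\lesssim\frac{\ell_0}{s}(T^2+s)^{1/2}\Big(T^2+\frac{Z^2}{d^2}\Big)^{1/2}\le\frac\ell d\,(T+\sqrt d)\Big(T+\frac Zd\Big).
\end{align*}
With (\ref{volume}) this proves (\ref{single}).

\subsection{The constant terms}
For $\Phi$ of level one put
\begin{align*}
c_\Phi(y)=y^{-1/2}\Big(\widehat\Phi(0;y)-\int\Phi\Big).
\end{align*}
If $\Phi$ has a fixed weight, then by Rankin--Selberg unfolding the Mellin transform of $c_\Phi$ is the inner product of $\Phi$ with the Eisenstein series of that weight on the critical line. Let $\Phi^\theta$ be the right translate of $\Phi$ by $\theta\in SO(2)$. Summing over the weights and using Plancherel's formula, we get
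\begin{align*}
\int_{SO(2)}\int_0^\infty|c_{\Phi^\theta}(y)|^2\frac{dy}{y}\,d\theta\ll\|\Phi\|^2.
\end{align*}
Rotations are generated by $\LE-\LF$. So Lemma \ref{sobolev} and Sobolev's inequality in $\theta$ give $\int|c_\Phi|^2dy/y\lesssim\Lambda^2T$. The same bound holds with $U^{-1}(\LH-iv_0)\Phi$ in place of $\Phi$, and $c_{\LH\Phi}=(y\partial_y+\half)c_\Phi$. Sobolev's inequality in $\log y$ and (\ref{volume}) now give
\begin{align*}
|c_\Phi(y)|^2\lesssim\Lambda^2TU\le T+\kappa^2.
\end{align*}
For the function (\ref{second}) the mean is
\begin{align*}
\int\Phi=\frac K2\int_0^\infty W_1\Big(\frac yT\Big)\overline{W_2\Big(\frac yT\Big)}e(y)\frac{dy}{y}\lesssim T^{-2}
\end{align*}
by partial integration. This proves the first assertion about $\widehat\Phi(0;y)$.

Finally, let $F$ be the Kirillov function of $\varphi_{W_1,\kappa}$ or of its translate by $\mw$. We claim that $F(y)\ll\min(1,\kappa/y)$. Only the translate needs an argument. By (\ref{closed}) and unitarity, $F$ and $(y\partial_y-it)F$ are bounded in $L^2(dy/y)$, so $F\ll1$. The same applies to $yF(y)/\kappa$, since $\mw$ exchanges $\LE$ and $-\LF$. Hence $\sum_na_f(n)^2|F(ny)|^2/n\lesssim1$ for $y\ge1/q$. Lemma \ref{shift} is proved.

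\section{An upper bound for bilinear forms}\label{secbil}

It remains to prove Lemma \ref{bilinear}. In this section $\lesssim$ hides a factor $c^\epsilon$, and constants may depend on $j$. We may suppose that $c$ is large, $\|\alpha\|_2=1$ and $\|\beta\|_\infty=L^{-1/2}$. Put
\begin{align*}
H=\lfloor\half c^{1/j}\rfloor,\qquad r=j+1.
\end{align*}

\subsection{Passing to words}
The group $SL_2(\Z)$ acts unitarily on functions on $\mathbb P^1(\Z/c\Z)$. Let $e_n$ be the function equal to $c^{-1/2}e(nx/c)$ at the points $(x:1)$, and to zero elsewhere. The $e_n$ with $n$ modulo $c$ are orthonormal. We have $\mn(h)e_n=e(-nh/c)e_n$ and $\langle\mw e_n,e_m\rangle=S(m,n;c)/c$. So with $\mathbf u=\sum\overline{\alpha_m}e_m$ and $\mathbf v=\sum\beta_ne_n$, we must show that $\langle\mw\mathbf v,\mathbf u\rangle\lesssim c^{-\delta_j}$.

Choose $m_1$ in the support of $\alpha$ and $m_2$ in the support of $\beta$, and set
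\begin{align*}
D_i=\frac1H\sum_{0\le h<H}e\Big(\frac{m_ih}{c}\Big)\mn(h).
\end{align*}
If $|n-m_i|\le L$, then $D_i$ multiplies $e_n$ by a number of modulus at least $2/\pi$, because $HL\le c/2$. So $\mathbf u=D_1^*\mathbf u_1$ and $\mathbf v=D_2\mathbf v_1$ with $\|\mathbf u_1\|,\|\mathbf v_1\|\ll1$. Let $C=D_1\mw D_2$. H\"older's inequality for the spectral measure of $C^*C$ gives
\begin{align*}
|\langle\mw\mathbf v,\mathbf u\rangle|^r\ll\|C\mathbf v_1\|^r\ll\|\cdots CC^*C\mathbf v_1\|,
\end{align*}
with $r$ alternating factors on the right. Each of $D_1$, $D_2^*$, $D_1^*D_1$ and $D_2D_2^*$ is a combination of the $\mn(h)$, $|h|<H$, with coefficients of modulus at most $1/H$. Hence
\begin{align}\label{words}
|\langle\mw\mathbf v,\mathbf u\rangle|^r\ll\frac{1}{H^r}\Big\|\sum_{\bh\in\mathcal H}\theta_{\bh}\,g_{\bh}\mathbf v\Big\|+\frac1H,\qquad g_{\bh}=\mn(h_r)\mw\cdots\mn(h_1)\mw.
\end{align}
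Here $|\theta_{\bh}|\le1$, and $\mathcal H$ is the set of $r$-tuples with $2\le|h_i|<H$. The term $1/H$ accounts for the tuples with some $|h_i|\le1$.

\subsection{Counting first columns}
We claim that
\begin{align}\label{collisions}
\#\Big\{(\bh,\bh')\in\mathcal H^2:\ g_{\bh}\tbinom10\equiv g_{\bh'}\tbinom10\bmod c\Big\}\lesssim H^r.
\end{align}
The first column of $g_{\bh}$ has entries $p_{j+1},p_j$, where $p_{-1}=0$, $p_0=1$ and $p_i=h_ip_{i-1}-p_{i-2}$. By induction $|p_i|>|p_{i-1}|$ and
\begin{align*}
|h_1\cdots h_i|\ll|p_i|\le H^i.
\end{align*}
Since $|p_i/p_{i-1}-h_i|<1$, the integers $p_j$ and $p_{j-1}$ determine $h_1,\dots,h_j$ up to $O(1)$ choices.

Consider a pair counted in (\ref{collisions}), and put $u=h_r-h_r'$. As $H^j\le c/4$, we have $p_j=p_j'$ and
\begin{align}\label{congruence}
up_j\equiv p_{j-1}-p_{j-1}'\bmod c.
\end{align}
So $\bh$ and $u$ determine $p'_{j-1}$, and hence determine $\bh'$ up to $O(1)$ choices. The pairs with $u=0$ therefore number $O(H^r)$.

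If $u\ne0$, then (\ref{congruence}) and the recurrence give
\begin{align*}
uh_jp_{j-1}=lc+O(H^{j-1})
\end{align*}
for an integer $l\ll H$. Fix $h_1,\dots,h_{j-1}$, $h_r$ and $l$. The nonzero integer $uh_j$ then lies in an interval of length $\ll H^{j-1}/|h_1\cdots h_{j-1}|$. By the divisor bound there are $\lesssim H^{j-1}/|h_1\cdots h_{j-1}|$ choices of $(u,h_j)$. Summing over the fixed variables gives $\lesssim H^{j+1}$, which proves (\ref{collisions}).

\subsection{Grouping by cusps}
Sort the tuples $\bh$ according to the point $\mathfrak z=g_{\bh}\infty$ of $\mathbb P^1(\Z/c\Z)$, and choose one matrix $g_{\mathfrak z}$ from each nonempty class $\mathcal H_{\mathfrak z}$. For $\bh\in\mathcal H_{\mathfrak z}$,
\begin{align*}
g_{\mathfrak z}^{-1}g_{\bh}\equiv\mat{a_{\bh}}{*}{0}{\overline{a_{\bh}}}\bmod c
\end{align*}
with $a_{\bh}$ a unit. Let $n_{\mathfrak z}=|\mathcal H_{\mathfrak z}|$, and let $E_{\mathfrak z}$ count the pairs in $\mathcal H_{\mathfrak z}^2$ with $a_{\bh}=a_{\bh'}$. There are $\lesssim c$ classes, $\sum n_{\mathfrak z}\ll H^r$, and $\sum E_{\mathfrak z}\lesssim H^r$ by (\ref{collisions}).

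The triangular matrix above sends $e_n$ to a unimodular multiple of $e_{n'}$, where $a_{\bh}^2n'\equiv n$. For a unit $b$, let $\lambda(b)$ be the length of the shortest nonzero vector in the lattice $\{(m,n):m\equiv bn\bmod c\}$. This lattice has covolume $c$, so any square of side $L$ contains $\ll1+L/\lambda(b)+L^2/c$ of its points. Thus for $\bh$ and $\bh'$ in the same class,
\begin{align}\label{gram}
\langle g_{\bh}\mathbf v,g_{\bh'}\mathbf v\rangle\ll\frac1L+\frac Lc+\frac{1}{\lambda(b)},\qquad b\equiv a_{\bh}^2\,\overline{a_{\bh'}}^{\,2}.
\end{align}
The first two terms are $\ll c^{-1/(2j)}$.

A nonzero vector $(m,n)$ belongs to the lattices of at most $\gcd(m,n)$ residues $b$. So $\lambda(b)\le Y$ holds for $\lesssim Y^2$ units $b$, and each of them has $\lesssim1$ square roots. By Cauchy's inequality, each value of $a_{\bh}\overline{a_{\bh'}}$ occurs at most $E_{\mathfrak z}$ times. Splitting $\lambda(b)$ into dyadic ranges, we obtain
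\begin{align*}
\sum_{\bh,\bh'\in\mathcal H_{\mathfrak z}}\frac1{\lambda(b)}\lesssim\max_Y\ \min\Big(YE_{\mathfrak z},\frac{n_{\mathfrak z}^2}{Y}\Big)\le n_{\mathfrak z}E_{\mathfrak z}^{1/2}.
\end{align*}
In (\ref{words}) we use the triangle inequality between the classes, and (\ref{gram}) within each class. By H\"older's inequality,
\begin{align*}
|\langle\mw\mathbf v,\mathbf u\rangle|^r&\lesssim\frac1{H^r}\sum_{\mathfrak z}\Big(c^{-\frac1{4j}}n_{\mathfrak z}+n_{\mathfrak z}^{1/2}E_{\mathfrak z}^{1/4}\Big)+\frac1H\\
&\lesssim c^{-\frac1{4j}}+\Big(\frac{c}{H^r}\Big)^{1/4}\ll c^{-\frac1{4j}}.
\end{align*}
Taking $r$-th roots proves Lemma \ref{bilinear}.

\begin{thebibliography}{99}

\bibitem{BR} J. Bernstein and A. Reznikov, \emph{Sobolev norms of automorphic functionals}, Int. Math. Res. Not. (2002), no. 40, 2155--2174.

\bibitem{BFKMM} V. Blomer, \'E. Fouvry, E. Kowalski, Ph. Michel and D. Mili\'cevi\'c, \emph{On moments of twisted $L$-functions}, Amer. J. Math. \textbf{139} (2017), 707--768.

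\bibitem{BFKMMS} V. Blomer, \'E. Fouvry, E. Kowalski, Ph. Michel, D. Mili\'cevi\'c and W. Sawin, \emph{The second moment theory of families of $L$-functions}, Mem. Amer. Math. Soc. \textbf{282} (2023), no. 1394.

\bibitem{BH1} V. Blomer and G. Harcos, \emph{The spectral decomposition of shifted convolution sums}, Duke Math. J. \textbf{144} (2008), 321--339.

\bibitem{BH2} V. Blomer and G. Harcos, \emph{Twisted $L$-functions over number fields and Hilbert's eleventh problem}, Geom. Funct. Anal. \textbf{20} (2010), 1--52.

\bibitem{BM} V. Blomer and D. Mili\'cevi\'c, \emph{The second moment of twisted modular $L$-functions}, Geom. Funct. Anal. \textbf{25} (2015), 453--516.

\bibitem{BP} V. Blomer and A. Pascadi, \emph{Bilinear forms with Kloosterman sums via quadratic characters}, arXiv:2607.24311.

\bibitem{CFKRS} J. B. Conrey, D. W. Farmer, J. P. Keating, M. O. Rubinstein and N. C. Snaith, \emph{Integral moments of $L$-functions}, Proc. London Math. Soc. \textbf{91} (2005), 33--104.

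\bibitem{DI} J.-M. Deshouillers and H. Iwaniec, \emph{Kloosterman sums and Fourier coefficients of cusp forms}, Invent. Math. \textbf{70} (1982), 219--288.

\bibitem{GKR} P. Gao, R. Khan and G. Ricotta, \emph{The second moment of Dirichlet twists of Hecke $L$-functions}, Acta Arith. \textbf{140} (2009), 57--65.

\bibitem{GZ} P. Gao and L. Zhao, \emph{Twisted second moment of modular $L$-functions to a fixed modulus}, arXiv:2504.02225.

\bibitem{HL} J. Hoffstein and P. Lockhart, \emph{Coefficients of Maass forms and the Siegel zero}, with an appendix by D. Goldfeld, J. Hoffstein and D. Lieman, Ann. of Math. \textbf{140} (1994), 161--181.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc. Colloq. Publ. 53, Providence, RI, 2004.

\bibitem{KMS} E. Kowalski, Ph. Michel and W. Sawin, \emph{Bilinear forms with Kloosterman sums and applications}, Ann. of Math. \textbf{186} (2017), 413--500.

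\bibitem{MQW} D. Mili\'cevi\'c, X. Qin and X. Wu, \emph{Bilinear forms with Kloosterman sums and moments of twisted $L$-functions}, arXiv:2511.07550.

\bibitem{Pa} A. Pascadi, \emph{Non-abelian amplification and bilinear forms with Kloosterman sums}, preprint, 2025.

\bibitem{Sh} I. D. Shkredov, \emph{Modular hyperbolas and bilinear forms of Kloosterman sums}, J. Number Theory \textbf{220} (2021), 182--211.

\bibitem{St} T. Stefanicki, \emph{Non-vanishing of $L$-functions attached to automorphic representations of $GL(2)$ over $\mathbb Q$}, J. Reine Angew. Math. \textbf{474} (1996), 1--24.

\bibitem{Ve} A. Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. \textbf{172} (2010), 989--1094.

\bibitem{Yo} M. P. Young, \emph{Explicit calculations with Eisenstein series}, J. Number Theory \textbf{199} (2019), 1--48.

\end{thebibliography}

\end{document}
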